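\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[A subexponential diameter bound]{A Subexponential Diameter Bound for Finite Simple Groups of Large Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Babai's conjecture predicts that every connected Cayley graph of a non-abelian finite simple group $G$ has diameter $(\log|G|)^{O(1)}$. For groups of Lie type of rank $n$ over a field of bounded size, the best bound so far was $\exp(O(n(\log n)^2))$. We lower this to $\exp(O(n^{3/4}(\log n)^{5/4}))$, and to $q^{O(n^{3/4}(\log n)^{5/4})}$ over an arbitrary field $\F_q$. We also prove the conjecture, in all ranks, for generating sets with at least $|G|^\delta$ elements, for any fixed $\delta>0$.
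\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and Background}

Let $G$ be a finite group with a symmetric generating set $S$. We write $\diam(G,S)$ for the diameter of the Cayley graph $\Gamma(G,S)$, that is, the least $d$ such that every element of $G$ is a word of length at most $d$ in $S$. The maximum over all $S$ is $\diam(G)$. The central problem about this quantity is the following.

\begin{conj}[Babai, \cite{BS92}]\label{conj:babai}
Every non-abelian finite simple group $G$ satisfies $\diam(G)\le(\log|G|)^{O(1)}$.
\end{conj}

Helfgott \cite{H08} proved this for $\mathrm{PSL}_2(\F_p)$, and his work led to a solution in bounded rank.

\begin{thm}[Pyber and Szab\'o \cite{PS16}; Breuillard, Green and Tao \cite{BGT11}]\label{thm:bounded}
If $G$ is a finite simple group of Lie type of rank $n$, then $\diam(G)\le(\log|G|)^{C(n)}$, where $C(n)$ depends only on $n$.
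\end{thm}

Bajpai, Dona and Helfgott \cite{BDH} obtained $C(n)=O(n^4)$ for untwisted classical groups in characteristic larger than $n$. For alternating groups, Helfgott and Seress \cite{HS14} proved a bound that is quasi-polynomial in the degree. For all non-abelian finite simple groups, Breuillard and Tointon \cite{BT16} showed that $\diam(G)\le\max(|G|^\eps,C_\eps)$ for each $\eps>0$.

Much less is known for classical groups of large rank $n$ over a small field $\F_q$. Biswas and Yang \cite{BY17} proved the bound $q^{O(n(\log n+\log q)^3)}$, and their method was then refined as follows.

\begin{thm}[Halasi, Mar\'oti, Pyber and Qiao, \cite{HMPQ19}]
If $G$ is a finite simple group of Lie type of rank $n\ge2$ over $\F_q$, then $\diam(G)\le q^{O(n(\log n)^2)}$.
\end{thm}

This has remained the best general bound. Eberhard, Maini, Sabatini and Tracey \cite{EMST26} single out its improvement to $q^{O(n)}$ as one of the two missing cases of the conjecture that transitive permutation groups have polynomial diameter. Stronger bounds are known for special generating sets, such as random ones \cite{EJ22} and those containing a transvection \cite{Ha20,GHS22,Eb23}.

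The arguments of \cite{BY17,HMPQ19} bound the diameter of a Schreier graph by its number of vertices, and raise matrices to powers as large as their orders. Each of these operations can cost about $q^n$. We avoid both, and obtain a bound that is subexponential in the rank.

\begin{thm}[Main Theorem]\label{thm:main}
Let $G$ be a finite simple group of Lie type of rank $n$ over $\F_q$. Then
\[
\diam(G)\le\exp\Big(O\big(n^{3/4}(\log q\cdot\log nq)^{1/4}\log\log|G|\big)\Big)\le q^{O(n^{3/4}(\log 2n)^{5/4})}.
\]
In particular, if $q$ is bounded, then
\[
\diam(G)\le\exp\big(O((\log|G|)^{3/8}(\log\log|G|)^{5/4})\big).
\]
\end{thm}

This falls short of Conjecture~\ref{conj:babai}, which asks for $n^{O(1)}$ when $q$ is bounded. Also, the bound of \cite{BDH}, where it applies, is better once $\log q$ is much larger than $n^{13/2}$. We do reach the conjectured bound for large generating sets.

\begin{thm}\label{thm:large}
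There is an absolute constant $C$ with the following property. Let $G$ be a finite simple group of Lie type of rank $n$ over $\F_q$, and let $S$ be a symmetric generating set with
\[
\log|S|\ge Cn^{3/2}(\log q\cdot\log nq)^{1/2}.
\]
Then $\diam(G,S)\le(\log|G|)^{C\log|G|/\log|S|}$. In particular, for each $\delta>0$, every symmetric generating set with $|S|\ge|G|^\delta$ satisfies $\diam(G,S)\le(\log|G|)^{O_\delta(1)}$.
\end{thm}

The closest earlier result on large sets appears to be that of Evra, Kindler and Lifshitz \cite{EKL24}: if $A\subseteq\SL_n(\F_q)$ has density $\alpha$, then $AA^{-1}AA^{-1}$ contains a subgroup of density $\alpha^{O(1)}$.

\subsection{Preliminaries}

Until Section~\ref{sec:impl}, $G$ is a non-abelian finite simple group and $L=\lceil\log_2|G|\rceil$. We assume that $|G|$ exceeds a suitable absolute constant. Other logarithms are natural, and implied constants are absolute unless indicated otherwise.

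Generating sets are taken to be symmetric and to contain $1$. For such a set $T$, we write $\ell(g)$ for the length of $g$ as a word in $T$, and $T^r=\{g:\ell(g)\le r\}$. The following is a form of a lemma of Milnor; compare \cite[Lemma 3.1]{EMST26}.

\begin{lem}\label{lem:conj}
Let $T$ generate $G$ and let $g\ne1$. Then $G$ is generated by at most $L$ conjugates $x^{-1}gx$ with $x\in T^L$.
\end{lem}

\begin{proof}
Start with $g$. If the conjugates chosen so far generate a proper subgroup, this subgroup is not normal, so conjugating one of them by some element of $T$ gives an element outside it. Add that element. Each step at least doubles the order of the subgroup.
\end{proof}

Suppose that $G$ acts on a finite set $X$. It then acts on functions by $(gf)(x)=f(g^{-1}x)$. We give $X$ the uniform probability measure, write $\|f\|$ for the $L^2$ norm, and put
\[
\kappa_T(f)=\max_{t\in T}\|tf-f\|.
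\]

\begin{lem}[Smoothing]\label{lem:smooth}
Let $T$ generate $G$, let $R\ge1$, and let $\nu$ be the probability measure on $G$ proportional to $e^{-\ell(h)/R}$. For $f:X\to\mathbb{C}$ with $|f|\le1$, put $F=\sum_h\nu(h)\,hf$.
\begin{enumerate}
\item $\|F-f\|\le RL\,\kappa_T(f)$.
\item If $\ell(g)\le R$, then $gF-F=\sum_hc_g(h)\nu(h)\,hf$ for real numbers $c_g(h)$ with $|c_g(h)|\le2\ell(g)/R$. In particular, $|gF-F|\le2\ell(g)/R$ everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\nu(h)\le e^{-\ell(h)/R}$, so $\sum_h\nu(h)\ell(h)\le R\sum_h\nu(h)\log(1/\nu(h))\le RL$. Since $\|hf-f\|\le\ell(h)\kappa_T(f)$, this gives (1). For (2), take $c_g(h)=\nu(g^{-1}h)/\nu(h)-1$. Its absolute value is at most $e^{\ell(g)/R}-1\le2\ell(g)/R$.
\end{proof}

We also need one fact from character theory.

\begin{thm}[Gluck, \cite{Gl95}; see also \cite{Li}]\label{thm:gluck}
Let $G$ be a finite simple group of Lie type over $\F_q$. For each $g\ne1$ and each non-trivial irreducible character $\chi$, we have $|\chi(g)|/\chi(1)\le\min(19/20,Cq^{-1/2})$, where $C$ is absolute.
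\end{thm}

\subsection{Outline of the Proof}

One device is used in two different places. Suppose that a generating set moves some vector very little. We look for an element $g\ne1$ whose short conjugates move that vector, or a nearby one, even less. By Lemma~\ref{lem:conj} these conjugates form a new generating set, and this improvement cannot go on forever. The proof has four steps.

\begin{enumerate}
\item If $T$ is somewhat larger than a transitive $G$-set $X$, then dense subsets of $X$ expand under $T$. Here $g$ is an element fixing a small random sample of $X$. See Section~\ref{sec:sample}.
\item If $X=G/P$ and $P$ has a suitable abelian quotient $P/P'$, then short words reach most of $G/P'$ as well. In a classical group this makes large generating sets grow, which proves Theorem~\ref{thm:large}. See Sections~\ref{sec:abelian} and~\ref{sec:classical}.
\item For a random walk with a tiny spectral gap, the displacements of a top eigenvector lie close to an almost invariant subspace. Its dimension is controlled by the entropy of the walk. See Section~\ref{sec:entropy}.
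\item If balls are large compared with this dimension, then pigeonholing and commutators produce $g$. For the slowest walk on $G$ this is impossible. We deduce that its balls grow at least like $\exp(c(\log r/\log L)^2)$, so that Theorem~\ref{thm:large} eventually applies. See Section~\ref{sec:comm}.
\end{enumerate}

Steps (3) and (4) borrow from work on Gromov's theorem on groups of polynomial growth. Extracting a finite-dimensional representation from slow entropy growth is an idea of Ozawa \cite{Oz18}; see also \cite{EO18}. The comparison of entropy increments with Hellinger distance is as in \cite{BDKY15}. Pigeonholing in an orthogonal group and then taking commutators goes back to Jordan and Bieberbach, and was used quantitatively by Shalom and Tao \cite{ST10}. No result of these papers is needed below.

\section{Sampling and Expansion of Dense Sets}
\label{sec:sample}

The goal of this section is to show that a large generating set has a ball of polynomial radius covering almost all of a given $G$-set. We fix a transitive $G$-set $X$, a subgroup $U\le G$ and an integer $s\ge1$, and put
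\[
\vartheta=\max_{\chi\ne1}\frac1{|U|}\sum_{u\in U}\frac{\chi(u)}{\chi(1)},\qquad \zeta=\vartheta^{s/8},\qquad\Omega=|G:C_G(U)|^s,
\]
where $\chi$ runs over the irreducible characters of $G$.

\begin{de}
A \emph{sample} is a tuple $\omega=(x,U_1,\dots,U_s)$, where $x\in X$ and the conjugates $U_i$ of $U$ are chosen uniformly and independently. Its \emph{points} are the elements $u_1\cdots u_sx$ with $u_i\in U_i$. For a function $\varphi$ on $X$, we write $\E_\omega\varphi$ for the average of $\varphi(u_1\cdots u_sx)$ over all choices of the $u_i$. We let $K_\omega$ be the group of elements that fix $x$ and centralize every $U_i$.
\end{de}

The group $K_\omega$ fixes every point of $\omega$, and its index in $G$ is at most $\Omega|X|$.

\begin{lem}\label{lem:sample}
If $\varphi:X\to[0,1]$ has mean $\bar\varphi$, then the expected value of $|\E_\omega\varphi-\bar\varphi|$ is at most $\zeta^4$.
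\end{lem}

\begin{proof}
Let $\Pi_i$ be the orthogonal projection onto the $U_i$-invariant functions. Then $\E_\omega\varphi=(\Pi_s\cdots\Pi_1\varphi)(x)$. The expectation of $\Pi_i$ acts on the $\chi$-isotypic component as the scalar $|U|^{-1}\sum_u\chi(u)/\chi(1)$. Hence, for a fixed $\psi$ of mean zero, the expectation of $\|\Pi_i\psi\|^2=\langle\Pi_i\psi,\psi\rangle$ is at most $\vartheta\|\psi\|^2$. Applying this $s$ times, we see that $\E_\omega\varphi-\bar\varphi$ has second moment at most $\vartheta^s=\zeta^8$.
\end{proof}

\begin{prop}\label{prop:poincare}
Let $T$ generate $G$, and suppose that $|T|>\Omega|X|$. Then every $f:X\to[0,1]$, with mean $\bar f$, satisfies
\[
\|f-\bar f\|\le4L^2\kappa_T(f)+18L^3\zeta.
\]
\end{prop}

\begin{proof}
We may assume that $18L^3\zeta<1$. Put $\kappa_0=2\kappa_T(f)$, and $\kappa_j=6\zeta2^{-j}$ for $j\ge1$. For $0\le j\le L$, we construct a generating set $T_j$ and a function $f_j:X\to[0,1]$ of mean $\bar f$ such that
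\begin{enumerate}
\item $\kappa_{T_j}(f_j)\le\kappa_j$;
\item $T_j\cap K_\omega\ne\{1\}$ with probability at least $1-j\zeta^2$.
\end{enumerate}

\emph{Initial step.} Take $f_0=f$ and $T_0=T^2$. For every $\omega$, two elements of $T$ lie in the same coset of $K_\omega$, so (2) holds.

\emph{Inductive step.} Let $j<L$. Apply Lemma~\ref{lem:smooth} to $T_j$ and $f_j$ with $R=2^{j+1}L$, and call the resulting measure $\nu$ and the resulting function $f_{j+1}$. For $h,h'\in G$, let $\varphi_{h,h'}$ be the pointwise product of $hf_j$ and $h'f_j$. Call $\omega$ \emph{good} if
\[
\sum_{h,h'}\nu(h)\nu(h')\,|\E_\omega\varphi_{h,h'}-\bar\varphi_{h,h'}|\le\zeta^2.
\]
By Lemma~\ref{lem:sample} and Markov's inequality, $\omega$ is good with probability at least $1-\zeta^2$.

Let $\omega$ be good, let $g\in T_j\cap K_\omega$, and let $y\in T_j^L$. The function $v=gyf_{j+1}-yf_{j+1}$ vanishes at the points of $\omega$, because $g$ fixes them. By Lemma~\ref{lem:smooth}(2), we have $v=\sum_hc(h)\nu(h)\,hf_j$ with $|c(h)|\le6L/R$. Therefore
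\[
\|v\|^2=\|v\|^2-\E_\omega v^2=\sum_{h,h'}c(h)c(h')\nu(h)\nu(h')(\bar\varphi_{h,h'}-\E_\omega\varphi_{h,h'})\le\Big(\frac{6L\zeta}R\Big)^2=\kappa_{j+1}^2.
\]
It follows that $y^{-1}gy$ belongs to the symmetric set
\[
T_{j+1}=\{h\in G:\|hf_{j+1}-f_{j+1}\|\le\kappa_{j+1}\}.
\]
Taking $y=1$ gives (2) for $T_{j+1}$. Since $(j+1)\zeta^2<1$, some good $\omega$ has an element $g\ne1$ in $T_j\cap K_\omega$. So $T_{j+1}$ generates $G$ by Lemma~\ref{lem:conj}.

\emph{Conclusion.} By Lemma~\ref{lem:smooth}(1), we have $\|f_1-f_0\|\le4L^2\kappa_T(f)$, and $\|f_{j+1}-f_j\|\le12L^2\zeta$ for $j\ge1$. Every $g\in G$ has length at most $2^L$ in $T_L$, so $\|gf_L-f_L\|\le6\zeta$. Averaging over $g$ gives $\|f_L-\bar f\|\le6\zeta$. Now add these estimates.
\end{proof}

The next proof uses the standard ball-growing argument for graph partitions; see, for example, \cite{LR99}.

\begin{cor}\label{cor:ball}
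Suppose that $\zeta\le L^{-14}$. If $T$ generates $G$ and $|T|>\Omega|X|$, then for some $x\in X$ the ball $T^{L^6}x$ has density at least $1-L^{-20}$ in $X$.
\end{cor}

\begin{proof}
Let $Y\subseteq X$, and let $\eta$ be the smaller of the densities of $Y$ and $X\setminus Y$. If $\eta\ge L^{-20}$, then Proposition~\ref{prop:poincare} gives $4L^2\kappa_T(1_Y)\ge\frac12\sqrt{\eta/2}$. As $\|t1_Y-1_Y\|^2=2|tY\setminus Y|/|X|$, this means that
\begin{equation}\label{eq:expand}
|TY\setminus Y|\ge\frac{\eta|X|}{256L^4}.
\end{equation}

We claim that some ball of radius $600L^5$ has density at least $1/4$. Suppose not. Starting from the empty set, we build a set $Y$ with $|TY\setminus Y|\le|Y|/(300L^4)$. While $Y$ has density less than $1/4$, pick $x\notin Y$ and put $Y_j=T^jx\setminus Y$. Since $|X|\le2^L$, there is $j<600L^5$ with $|Y_{j+1}|\le(1+1/(300L^4))|Y_j|$. Replace $Y$ by $Y\cup Y_j$. All new boundary points lie in $Y_{j+1}\setminus Y_j$, so the required inequality persists. The process ends with a set of density in $[1/4,1/2)$, which contradicts \eqref{eq:expand}.

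By \eqref{eq:expand} again, a ball of density $1/4$ reaches density $1-L^{-20}$ after $O(L^4\log L)$ more steps.
\end{proof}

\section{Growth from Abelian Quotients}
\label{sec:abelian}

We now lift Corollary~\ref{cor:ball} from $G/P$ to a covering space $G/P'$. We keep the notation $\zeta$ and $\Omega$, and assume that $\zeta\le L^{-14}$.

\begin{de}
Subgroups $P'\trianglelefteq P$ of $G$ form a \emph{scalar pair} if $P/P'$ is an elementary abelian $p$-group and, for each $\lambda\in\F_p^\times$, some element of $N_G(P)\cap N_G(P')$ acts on $P/P'$ as multiplication by $\lambda$.
\end{de}

If short words reached every coset of $P$, then Schreier's lemma would give short generators for $P$. The following lemma is a substitute when a few cosets are missed.

\begin{lem}\label{lem:schreier}
Let $T$ generate $G$, let $r=L^6$, and let $P$ be a subgroup such that $T^rP$ has density at least $1-L^{-20}$ in $G$. Then no non-trivial homomorphism $\chi:P\to\mathbb{C}^\times$ is trivial on $T^{2r+1}\cap P$.
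\end{lem}

\begin{proof}
Suppose that $\chi$ is such a homomorphism, and put $Y=T^rP$. Let $\cF$ be the set of functions $f$ from $G$ to the closed unit disc such that
\[
f(gy)=f(g)\chi(y)\quad(g\in G,\ y\in P),\qquad f=1\text{ on }T^r.
\]
These conditions are consistent, since $\chi$ is trivial on $T^{2r}\cap P$. So $\cF$ is non-empty and compact. Its members agree on $Y$, and have modulus $1$ there.

Let $t\in T$, and suppose that $g=g_1y_1$ and $t^{-1}g=g_2y_2$ with $g_i\in T^r$ and $y_i\in P$. Then $y_2y_1^{-1}=g_2^{-1}t^{-1}g_1\in T^{2r+1}$, so $f(t^{-1}g)=f(g)$ for all $f\in\cF$. Hence
\begin{equation}\label{eq:support}
tf-f\text{ is supported on a set of density at most }2L^{-20}\qquad(f\in\cF,\ t\in T).
\end{equation}

Choose $f\in\cF$ minimizing $\kappa=\kappa_T(f)$. Then $\kappa\le3L^{-10}$ by \eqref{eq:support}. Also $\kappa>0$, because $f$ is not constant and $T$ generates $G$. Let $F$ be the smoothing of $f$ with $R=1/(10L\kappa)\ge L^9/30$. Then $F(gy)=F(g)\chi(y)$ for $y\in P$, and Lemma~\ref{lem:smooth} gives
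\[
\|F-f\|\le\tfrac1{10},\qquad|tF-F|\le2/R\quad(t\in T).
\]
Put $z=F(1)$. The second inequality shows that $|F-zf|\le2r/R\le60L^{-3}$ on $Y$. The first then shows that $|z|\ge1/2$.

Let $F'$ be $F/z$ followed by the nearest-point projection onto the unit disc. This projection is $1$-Lipschitz and commutes with rotations. Define $f'$ to be $f$ on $Y$ and $F'$ elsewhere. Then $f'\in\cF$ and $|f'-F'|\le4r/R$ everywhere. So, for $t\in T$,
\[
|tf'-f'|\le\frac4R+\frac{8r}R\le120L^7\kappa.
\]
By \eqref{eq:support}, $\kappa_T(f')\le120\sqrt2\,L^{-3}\kappa<\kappa$. This contradicts the choice of $f$.
\end{proof}

\begin{prop}\label{prop:jump}
Let $P'\trianglelefteq P$ be a scalar pair, and let $T$ generate $G$. If $|T|>\Omega|G:P|$, then $|T^{L^8}|>\frac12|G:P'|$.
\end{prop}

\begin{proof}
Put $r=L^6$. By Corollary~\ref{cor:ball}, after conjugating $P$ and $P'$ we may assume that $T^rP$ has density at least $1-L^{-20}$ in $G$. By Lemma~\ref{lem:schreier}, the image of $T^{2r+1}\cap P$ spans $P/P'$, so it contains a basis of at most $L$ elements.

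Let $w\in N_G(P)\cap N_G(P')$ act on $P/P'$ as $\lambda$. The sets $T^rP$ and $T^rPw=T^rwP$ have density more than $1/2$, so they meet. Thus $wP$ contains an element of $T^{2r}$, and this element also acts as $\lambda$. It follows that every multiple of a basis element has a representative in $P$ of length at most $6r+1$. So every element of $P/P'$ has one of length at most $L(6r+1)$.

Consequently $T^{r+L(6r+1)}$ meets every coset of $P'$ inside $T^rP$. There are more than $\frac12|G:P'|$ such cosets.
\end{proof}

\section{Large Generating Sets of Classical Groups}
\label{sec:classical}

In this section we prove Theorem~\ref{thm:large}. By Theorem~\ref{thm:bounded}, we may assume that the rank is large. So $G=\widehat G/Z(\widehat G)$, where $\widehat G$ is a special linear, symplectic or special unitary group, or the derived subgroup of an orthogonal group. In the last case we may assume that the bilinear form is non-degenerate. Let $\F$ be $\F_{q^2}$ in the unitary case and $\F_q$ otherwise, and put $q_0=|\F|$. Within this section, $n$ denotes the dimension of the natural module $V=\F^n$. This affects only the constants in the theorem.

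In the linear case, fix a basis $e_1,\dots,e_n$ and put $m=\lfloor n/2\rfloor$. In the other cases, fix a basis consisting of mutually orthogonal hyperbolic pairs $(e_1,f_1),\dots,(e_m,f_m)$ and at most two more vectors orthogonal to them.

For $k\le m$, the group $\SL_k(\F)$ acts on $\langle e_1,\dots,e_k\rangle$. If there is a form, we let it act dually on $\langle f_1,\dots,f_k\rangle$, and in all cases we let it fix the other basis vectors. Since $\SL_m(\F)$ is perfect, this embeds $\SL_k(\F)$ in $\widehat G$. For $2a+1\le m$, put
\[
Q_a=\left\{\begin{pmatrix}I_a&Y\\0&I_a\end{pmatrix}:Y\in M_a(\F)\right\}\le\SL_{2a}(\F).
\]
This group is elementary abelian of order $q_0^{a^2}$. The matrix $\mathrm{diag}(\lambda I_a,I_a,\lambda^{-a})\in\SL_{2a+1}(\F)$ acts on it as multiplication by $\lambda$. A subgroup of $\widehat G$ that fixes $e_1$ meets the centre trivially, and we identify it with its image in $G$.

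\begin{lem}\label{lem:overhead}
For $U=Q_1$, one can choose $s$ so that $\zeta\le L^{-14}$ and $\Omega\le(nq)^{O(n)}$.
\end{lem}

\begin{proof}
Since $|U|\ge q$, Theorem~\ref{thm:gluck} gives $\vartheta\le q^{-c}$ for an absolute constant $c>0$. So we can take $s=O(1+\log L/\log q)$. If there is a form, then $U$ is centralized by the pointwise stabilizer of $e_1,e_2,f_1,f_2$. In the linear case, it is centralized by the stabilizer of $e_1$ and of the second coordinate function. Thus $\Omega\le q_0^{4ns}\le(qL)^{O(n)}$, and $L\le(nq)^{O(1)}$.
\end{proof}

Put $d=\lfloor n/10\rfloor$. In the linear case, let $v_1,\dots,v_J$ be the basis $e_1,\dots,e_n$. In the other cases, let it be the list of all basis vectors other than $f_1,\dots,f_d$, beginning with $e_1,\dots,e_m$. Let $P_i$ be the pointwise stabilizer of $v_1,\dots,v_i$.

\begin{lem}\label{lem:chain}
These subgroups have the following properties.
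\begin{enumerate}
\item $|G:P_i|\le q_0^{ni}$ and $|P_i:P_{i+1}|\le q_0^n$.
\item $|P_J|\le q_0^{n^2/100}$.
\item If $2a+1\le\min(i,d)$, then $P_i\trianglelefteq P_iQ_a$ is a scalar pair with quotient of order $q_0^{a^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $|V|=q_0^n$. In the linear case $P_J=1$. Otherwise the $v_i$ span $W^\perp$, where $W=\langle e_1,\dots,e_d\rangle$. For $g\in P_J$, the map $g-1$ kills $W^\perp$ and has image in $W$, which leaves at most $q_0^{d^2}$ possibilities. For (3), the group $\SL_{2a+1}(\F)$ preserves the span of $v_1,\dots,v_i$ and acts faithfully on it. So it normalizes $P_i$ and meets it trivially.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $T$ be any generating set satisfying the size hypothesis. Write $|T|=q_0^{tn}$, so that $t\le n$, and put $a=\lfloor t/30\rfloor$. Then $2a+1\le\min(t,d)$. If $C$ is large enough, then $a\ge t/50$, and Lemma~\ref{lem:overhead} gives
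\[
q_0^{a^2/4}\ge2\Omega q_0^n.
\]
Let $i\le J$ be the largest index with $|G:P_i|\le|T|q_0^{a^2/2}$. By Lemma~\ref{lem:chain}(1), we have $i\ge2a+1$. Since $|G:P_iQ_a|\le|T|q_0^{-a^2/2}<|T|/\Omega$, Proposition~\ref{prop:jump} gives $|T^{L^8}|>\frac12|G:P_i|$.

\emph{Case $i<J$.} By maximality, $|G:P_i|>|T|q_0^{a^2/2-n}$. Hence $|T^{L^8}|\ge|T|q_0^{a^2/4}$. So replacing $T$ by $T^{L^8}$ increases $t$ by at least $t^2/(10^4n)$.

\emph{Case $i=J$.} Now $|T^{L^8}|>\frac12|G|q_0^{-n^2/100}$. For $b=\lfloor n/5\rfloor$, this exceeds $\Omega|G:Q_b|$, because $n$ is large. Apply Proposition~\ref{prop:jump} to $T^{L^8}$ and the scalar pair $1\trianglelefteq Q_b$. We get $|T^{L^{16}}|>\frac12|G|$, so $T^{2L^{16}}=G$.

Start from $T=S\cup\{1\}$, and repeat the replacement for as long as the first case holds. The value of $t$ doubles within $O(n/t)$ replacements, and it never exceeds $n$. Summing a geometric series, we reach the second case after $O(n/t_0)$ replacements, where $t_0$ is the initial value of $t$. As $n/t_0=O(\log|G|/\log|S|)$, the bound follows.

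Finally, if $|S|\ge|G|^\delta$, then the size hypothesis holds once $n$ is large in terms of $\delta$. Theorem~\ref{thm:bounded} covers the remaining ranks.
\end{proof}

\section{Entropy and Almost Invariant Subspaces}
\label{sec:entropy}

We return to an arbitrary non-abelian finite simple group $G$. Let $\cH$ be the space of real functions of mean zero on $G$, with the left regular action. To a list $s_1,\dots,s_L$ that generates $G$, with repetitions allowed, we attach the measure
\[
\mu=\frac12\delta_1+\frac1{4L}\sum_{i=1}^L(\delta_{s_i}+\delta_{s_i^{-1}}).
\]
It acts on $\cH$ as a positive semidefinite operator. If $\lambda$ is the largest eigenvalue, then the \emph{gap} of the list is
\begin{equation}\label{eq:gap}
\gamma=1-\lambda=\min_{v\in\cH,\ \|v\|=1}\ \frac12\sum_t\mu(t)\|tv-v\|^2.
\end{equation}

\emph{For this section and the next, we fix a list whose gap $\gamma$ is as small as possible.} Let $T$ be the support of $\mu$, so that $\mu(t)\ge1/(4L)$ for $t\in T$. Let $\xi$ be a unit eigenvector for $\lambda$, and put $b(g)=g\xi-\xi$. By \eqref{eq:gap},
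\begin{equation}\label{eq:step}
\|b(t)\|\le\sqrt{8L\gamma}\qquad(t\in T).
\end{equation}

\begin{lem}\label{lem:gapdiam}
We have $\diam(G)\le2L/\gamma$ and $\diam(G,T)\ge(8L\gamma)^{-1/2}$.
\end{lem}

\begin{proof}
Every generating set contains a generating list of length $L$, and its gap is at least $\gamma$. After $\lceil L/\gamma\rceil$ steps, the corresponding walk differs from the uniform distribution by at most $e^{-L}<1/|G|$ at each point, so it has full support. The second bound follows from \eqref{eq:step}, as the average of $\|b(g)\|^2$ over $G$ is $2$.
\end{proof}

Let $X_j=t_1\cdots t_j$ be the random walk with steps of law $\mu$, and let $H_j$ be its Shannon entropy. The increment $H_{j+1}-H_j$ is the mutual information between $t_1$ and $X_{j+1}$. So it is non-negative and non-increasing in $j$; see \cite{KV83}. In particular, for even $r$,
\begin{equation}\label{eq:incr}
r(H_{r+1}-H_r)\le\min\big(L,\ 2(H_r-H_{r/2})\big).
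\end{equation}

For an operator $Y$ on $\cH$, put $\Phi(Y)=\sum_t\mu(t)\,tYt^{-1}$. Define
\[
c(t)=\frac{t\xi-\lambda\xi}{\sqrt{1-\lambda^2}},\qquad A=\sum_t\mu(t)\,c(t)\otimes c(t),\qquad A_r=\frac1r\sum_{j\ge0}\Big(1-\frac1r\Big)^j\Phi^j(A).
\]
The vector $c(t)$ has mean zero under $\mu$. The operators $A$ and $A_r$ are positive semidefinite of trace $1$, and
\begin{equation}\label{eq:resolvent}
A_r=\frac1rA+\Big(1-\frac1r\Big)\Phi(A_r).
\end{equation}

We call a pair $(r,\sigma)$ \emph{admissible} if $0<\sigma\le1$ and $r$ is an even integer with $16L^2/\sigma\le r\le1/(4\gamma)$. For such a pair, put
\[
Z=A_r+\sigma I,\qquad N=\tr(A_rZ^{-1})\le1/\sigma,\qquad a=\tr(AZ^{-1}).
\]

\begin{lem}\label{lem:W}
There is a function $W:G\to[0,\infty)$ such that
\begin{enumerate}
\item $xZx^{-1}\le(2+W(x))Z$ and $x^{-1}Z^{-1}x\le(2+W(x))Z^{-1}$ for all $x\in G$;
\item $\E\,W(X_j)\le2N\big((1-1/r)^{-j}-1\big)$ for all $j\ge0$;
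\item $W(t)\le1$ for all $t\in T$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D_x=Z^{-1/2}xZx^{-1}Z^{-1/2}$ and $W(x)=\tr(D_x+D_x^{-1}-2I)$. Each eigenvalue $y$ of $D_x$ satisfies $y+1/y\le2+W(x)$. Also $\tr D_x^{-1}=\tr D_{x^{-1}}$, so $W(x)=W(x^{-1})$. This proves (1).

Since $X_j$ and $X_j^{-1}$ have the same law, $\E\,W(X_j)=2\tr\big(Z^{-1}(\Phi^j(A_r)-A_r)\big)$. By \eqref{eq:resolvent}, $\Phi^j(A_r)\le(1-1/r)^{-j}A_r$, which proves (2). Taking $j=1$ gives $W(t)\le8LN/(r-1)\le1$.
\end{proof}

\begin{lem}\label{lem:info}
For every admissible pair, $a\le\min\big(128L,\ 256(H_r-H_{r/2})\big)$.
\end{lem}

\begin{proof}
We have
\[
X_k\xi-\lambda^k\xi=\sqrt{1-\lambda^2}\sum_{j=1}^k\lambda^{k-j}X_{j-1}c(t_j),
\]
and the summands are martingale differences. So, for $k\le r+1$, the covariance operator of $X_k\xi$ is at most
\[
(1-\lambda^2)\sum_{j=0}^r\Phi^j(A)\le4r(1-\lambda^2)A_r.
\]

For $t\in T$, let $p_t$ be the law of $tX_r$. Let $p$ be the law of $X_{r+1}$, and put $h_t=\sum_g(\sqrt{p_t(g)}-\sqrt{p(g)})^2$. This is at most the relative entropy of $p_t$ with respect to $p$. Hence
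\begin{equation}\label{eq:hell}
\sum_t\mu(t)h_t\le H_{r+1}-H_r.
\end{equation}
In particular, $h_t\le4L^2/r\le1/4$ by \eqref{eq:incr}.

Fix $t$. Put $u=Z^{-1}c(t)$ and $y_t=\langle u,c(t)\rangle=\langle u,Zu\rangle$, and consider the function
\[
\psi(g)=\frac{\langle u,\ g\xi-\lambda^{r+1}\xi\rangle}{\sqrt{1-\lambda^2}}.
\]
Under $p$, it has mean $0$ and variance at most $4r\langle u,A_ru\rangle\le4ry_t$. Under $p_t$, it has mean $\lambda^ry_t$ and variance at most $4r\langle u,tA_rt^{-1}u\rangle\le12ry_t$, by Lemma~\ref{lem:W}. The Cauchy--Schwarz inequality gives
\[
\lambda^{2r}y_t^2=\Big(\sum_g\psi(g)(p_t(g)-p(g))\Big)^2\le2h_t\sum_g\psi(g)^2(p_t(g)+p(g))\le2h_t(\lambda^{2r}y_t^2+16ry_t).
\]
Since $h_t\le1/4$ and $\lambda^{2r}\ge1/2$, we obtain $y_t\le128rh_t$. As $a=\sum_t\mu(t)y_t$, the lemma follows from \eqref{eq:hell} and \eqref{eq:incr}.
\end{proof}

Let $M=2^m$ be the least power of $2$ with $M\ge1024L$. To count the large eigenvalues of $A_r$, we use the quantity
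\[
\Psi(r,\sigma)=\log\det(I+A_r/\sigma).
\]

\begin{lem}\label{lem:logdet}
For every admissible pair, $\Psi(r/M,\sigma/2)\le\Psi(r,\sigma)+1024(H_r-H_{r/2})$.
\end{lem}

\begin{proof}
Put $\rho=r/M$. Let $j$ be a random integer, independent of the walk, taking each value $i\ge0$ with probability $\rho^{-1}(1-1/\rho)^i$. Then $A_\rho=\E\,X_jAX_j^{-1}$, and
\[
\E\,(1-1/r)^{-j}-1=\frac{\rho-1}{r-\rho}\le\frac2M.
\]
So Lemma~\ref{lem:W} gives
\[
\tr(A_\rho Z^{-1})=\E\tr(AX_j^{-1}Z^{-1}X_j)\le a(2+4N/M).
\]
By the concavity of $\log\det$,
\begin{align*}
\Psi(\rho,\sigma/2)-\Psi(r,\sigma)&=\log\det(\sigma I+2A_\rho)-\log\det Z\\
&\le\tr\big((2A_\rho-A_r)Z^{-1}\big)\le4a+(8a/M-1)N.
\end{align*}
By Lemma~\ref{lem:info}, the last term is not positive, and $4a\le1024(H_r-H_{r/2})$.
\end{proof}

\begin{prop}\label{prop:subspace}
Let $k$ be an integer such that $\tau=2^{k/100}\ge L$ and $M^{2k+1}\le1/(4\gamma)$. Then there is a subspace $E\le\cH$ with
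\[
\dim E\le\frac3k+\frac{3072\log|T^{M^{2k+1}}|}{km}
\]
such that, if $\Pi$ and $\Pi^\perp$ are the orthogonal projections onto $E$ and $E^\perp$, then every $g\in T^{\tau^5}$ satisfies
\begin{equation}\label{eq:three}
\|\Pi^\perp g\Pi\|\le\tau^{-95},\qquad\|b(g)\|\le\tau^6\sqrt\gamma,\qquad\|\Pi^\perp b(g)\|\le\tau^{-17}\sqrt\gamma.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $E$.} For $0\le j<m$ and $0\le i\le k$, put $r_{i,j}=2^jM^{2k-i}$. These are distinct powers of $2$ between $M^k$ and $M^{2k+1}$, and each pair $(r_{i,j},2^{-i})$ is admissible. The sum of all the differences $H_{r_{i,j}}-H_{r_{i,j}/2}$ is at most
\[
H_{M^{2k+1}}\le B:=\log|T^{M^{2k+1}}|.
\]
Choose $j$ for which the sum over $i$ is at most $B/m$, and put $r=r_{k,j}$. Since $\Psi(r_{0,j},1)\le\tr A_{r_{0,j}}=1$, applying Lemma~\ref{lem:logdet} $k$ times gives
\[
\Psi(r,2^{-k})\le1+1024B/m.
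\]
Each eigenvalue of $A_r$ larger than $2^{-k/2}$ contributes at least $k/3$ to the left side.

There are at most $2^{k/2}$ such eigenvalues, as $\tr A_r=1$. So $(2^{-k/2},2^{1-k/2})$ contains an open interval of length $2^{-k-1}$ free of eigenvalues. Let $E$ be the span of the eigenvectors whose eigenvalues lie above this interval. Then $\dim E$ is bounded as claimed.

\emph{Step 2: almost invariance.} By \eqref{eq:resolvent}, in the Hilbert--Schmidt norm,
\[
\sum_t\mu(t)\|tA_r-A_rt\|_{\mathrm{HS}}^2=2\tr\big(A_r(A_r-\Phi(A_r))\big)\le\frac2r\tr(A_rA)\le\frac2r.
\]
In an eigenbasis of $A_r$, each entry of $tA_r-A_rt$ is the corresponding entry of $t$ times a difference of eigenvalues. As $r\ge(1024L)^k$, it follows that
\[
\|\Pi^\perp t\Pi\|\le2^{k+1}\sqrt{8L/r}\le2^{-k}=\tau^{-100}\qquad(t\in T).
\]
The function $g\mapsto\|\Pi^\perp g\Pi\|$ is subadditive, so the first inequality of \eqref{eq:three} holds.

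\emph{Step 3: displacements.} With $Z=A_r+2^{-k}I$, we have $\Pi^\perp\le3\cdot2^{-k/2}Z^{-1}$. Lemma~\ref{lem:info} gives $\tr(A\Pi^\perp)\le384L\tau^{-50}$, and so $\|\Pi^\perp c(t)\|\le40L\tau^{-25}$ for $t\in T$. Now $b(t)=\sqrt{1-\lambda^2}\,c(t)-\gamma\xi$, where $1-\lambda^2\le2\gamma$ and $\sqrt\gamma\le\tau^{-100}$. Together with \eqref{eq:step}, this gives
\[
\|b(t)\|\le\tau\sqrt\gamma,\qquad\|\Pi^\perp b(t)\|\le\tau^{-23}\sqrt\gamma.
\]
If $g=t_1\cdots t_l$ with $l\le\tau^5$, then $b(g)=\sum_it_1\cdots t_{i-1}b(t_i)$. Hence $\|b(g)\|\le\tau^6\sqrt\gamma$, and
\[
\|\Pi^\perp b(g)\|\le\tau^5(\tau^{-23}+\tau^{-95}\tau)\sqrt\gamma\le\tau^{-17}\sqrt\gamma.\qedhere
\]
\end{proof}

\section{Commutators and the Slowest Walk}
\label{sec:comm}

In this section we use the minimality of $\gamma$ to show that the balls $T^r$ grow, and then prove the Main Theorem.

\begin{lem}\label{lem:comm}
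In the setting of Proposition~\ref{prop:subspace}, $|T^\tau|\le41^{(\dim E)^2}$.
\end{lem}

\begin{proof}
Suppose not. We construct a generating list whose gap is less than $\gamma$. Put $\alpha(g)=\|(g-1)\Pi\|$, and write $[g,h]=g^{-1}h^{-1}gh$. We shall use the identity
\begin{equation}\label{eq:commid}
gh-hg=(g-1)(h-1)-(h-1)(g-1).
\end{equation}
For $g,h,x\in T^{\tau^5}$, this identity and \eqref{eq:three} give
\begin{equation}\label{eq:alpha}
\alpha(x^{-1}gx)\le\alpha(g)+2\tau^{-95},\qquad\alpha([g,h])\le2\alpha(g)\alpha(h)+4\tau^{-95}.
\end{equation}

\emph{Initial step.} By a volume comparison, the unit ball of a real normed space of dimension $D$ contains at most $41^D$ points with mutual distances larger than $1/20$. So there are distinct $g,h\in T^\tau$ with $\|\Pi(g-h)\Pi\|\le1/20$. Then $g_0=h^{-1}g$ is a non-trivial element of length at most $2\tau$, and $\alpha(g_0)\le1/20+2\tau^{-95}\le1/10$.

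\emph{Inductive step.} Suppose that $g_i\ne1$. By Lemma~\ref{lem:conj}, and since $G$ has trivial centre, some conjugate $h_i=x^{-1}g_ix$ with $x\in T^L$ does not commute with $g_i$. Put $g_{i+1}=[g_i,h_i]\ne1$. Then $\ell(g_i)+2L\le4^{i+1}\tau$ by induction.

Let $j=\lceil\log_2k\rceil$. For $i\le j+1$, the elements $g_i$ and $h_i$ have length at most $64k^2\tau\le\tau^5$. So \eqref{eq:alpha} gives, by induction,
\[
\alpha(g_{i+1})\le2\alpha(g_i)^2+5\tau^{-95},\qquad4\alpha(g_i)\le\max\big(2^{-2^i},\ 40\tau^{-95}\big).
\]
Since $2^{-2^j}\le\tau^{-100}$, each of $\alpha(g_j)$, $\alpha(h_j)$ and $\alpha(g_{j+1})$ is at most $\tau^{-94}$.

\emph{Conclusion.} If $\alpha(g)\le\tau^{-94}$ and $y\in T^{\tau^5}$, then \eqref{eq:three} gives
\[
\|(g-1)b(y)\|\le\alpha(g)\|b(y)\|+2\|\Pi^\perp b(y)\|\le3\tau^{-17}\sqrt\gamma.
\]
Applying \eqref{eq:commid} to $\xi$, we find that
\[
\|b(g_{j+1})\|=\|(g_j-1)b(h_j)-(h_j-1)b(g_j)\|\le6\tau^{-17}\sqrt\gamma.
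\]
So, for every $x\in T^L$,
\[
\|b(x^{-1}g_{j+1}x)\|=\|b(g_{j+1})+(g_{j+1}-1)b(x)\|\le9\tau^{-17}\sqrt\gamma<\sqrt\gamma.
\]
By Lemma~\ref{lem:conj}, some list of $L$ such conjugates generates $G$. Taking $v=\xi$ in \eqref{eq:gap}, we see that its gap is less than $\gamma$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:growth}
There is an absolute constant $c>0$ such that
\[
\log|T^r|\ge c\Big(\frac{\log r}{\log L}\Big)^2\qquad\text{whenever }L\le r\le\gamma^{-1/4}.
\]
\end{prop}

\begin{proof}
Put $\beta(u)=\log|T^{e^u}|$ for $u$ in the interval $\mathcal I=[\log L,\frac14\log(1/\gamma)]$, which we may assume to be non-empty. Then $\gamma\le L^{-4}$, so $\gamma^{-1/4}\le\diam(G,T)$ by Lemma~\ref{lem:gapdiam}. Hence $\beta(u)\ge u$ on $\mathcal I$.

Put $K=600\log L$, and suppose that $v$ and $Kv$ both lie in $\mathcal I$. For $k=\lceil100v/\log2\rceil$, we have
\[
\tau\ge e^v\ge L,\qquad M^{2k+1}\le e^{Kv}\le\frac1{4\gamma},\qquad km\ge\frac{Kv}3.
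\]
So Proposition~\ref{prop:subspace} applies, and gives $\dim E=O(\beta(Kv)/(Kv))$. By Lemma~\ref{lem:comm}, there is an absolute constant $c_1\in(0,1]$ with
\begin{equation}\label{eq:rec}
\beta(Kv)\ge Kv\sqrt{c_1\beta(v)}.
\end{equation}

We claim that $\beta(u)\ge c_1(u/K)^2$ on $\mathcal I$. If $u<K\log L$, this follows from $\beta(u)\ge u$. Otherwise $u=Kv$ with $v\in\mathcal I$. If the claim holds at $v$, then \eqref{eq:rec} gives $\beta(u)\ge c_1v^2$, which is the claim at $u$. The proposition follows by induction.
\end{proof}

Before treating groups of Lie type, we note a consequence that uses no information about $G$ beyond its simplicity. It sharpens the bound of \cite{BT16} quoted in the introduction.

\begin{cor}
Every non-abelian finite simple group $G$ satisfies
\[
\diam(G)\le\exp\big(O(\sqrt{\log|G|}\,\log\log|G|)\big).
\]
\end{cor}

\begin{proof}
Either $\gamma^{-1/4}<L$, or we can take $r=\gamma^{-1/4}$ in Proposition~\ref{prop:growth}. In both cases $\log(1/\gamma)=O(\sqrt L\log L)$. Now use Lemma~\ref{lem:gapdiam}.
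\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B=Cn^{3/2}(\log q\cdot\log nq)^{1/2}$ be the threshold in Theorem~\ref{thm:large}. Put
\[
r=\exp\big(C'\sqrt B\log L\big),
\]
where $C'$ is an absolute constant large enough that $r\ge L$ and $c(\log r/\log L)^2\ge B$. We claim that $1/\gamma\le r^{O(1)}$.

This is clear if $r>\gamma^{-1/4}$. Otherwise Proposition~\ref{prop:growth} gives $\log|T^r|\ge B$, and Theorem~\ref{thm:large} applies to $T^r$. Since $\log|G|/B=O(\sqrt n)=O(\sqrt B)$, we get
\[
\diam(G,T)\le r\,L^{O(\sqrt B)}\le r^{O(1)}.
\]
The claim now follows from the second part of Lemma~\ref{lem:gapdiam}. The first part of that lemma gives $\diam(G)\le r^{O(1)}$, which is the first bound of the theorem.

The other bounds follow because $\log|G|$ is comparable to $n^2\log q$, while $\log nq=O(\log2n\cdot\log q)$ and $\log\log|G|=O(\log2n\cdot\sqrt{\log q})$.
\end{proof}

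\begin{rem}
The exponent $3/4$ is the product of $3/2$ and $1/2$. The first factor arises in Section~\ref{sec:classical}, where the gain $q^{a^2}$ must exceed the cost $(nq)^{O(n)}$ of sampling. The second arises from the pigeonhole argument in a space of dimension $(\dim E)^2$ in Lemma~\ref{lem:comm}. We do not know how to remove either loss.
\end{rem}

\section{Implications on Linear Groups, Transitive Groups and Mixing Time}
\label{sec:impl}

For a simple group $G$, let $d(G)$ be the least index of a proper subgroup. If $G$ is of Lie type of rank $n$ over $\F_q$, then $d(G)\ge q^{cn}$ for an absolute constant $c>0$, by the bounds of \cite{LS74}. So Theorem~\ref{thm:main} implies that
\begin{equation}\label{eq:poly}
\diam(G)\le d(G)^{O(1)}\qquad\text{for every simple group $G$ of Lie type.}
\end{equation}
This can be combined with two known reductions.

\begin{prop}[\cite{HMPQ19}, Theorem 1.2]
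Let $V$ be a finite vector space of characteristic $p$, and let $H\le\mathrm{GL}(V)$. Let $h$ be the largest diameter of a classical composition factor of $H$ in characteristic $p$, or $1$ if there is none. Then $\diam(H)\le|V|^{O(1)}h^2$.
\end{prop}

\begin{prop}[\cite{EMST26}, Corollary 1.5]
Let $H\le\mathrm{S}_N$ be transitive. If $\theta\ge1$ and every non-abelian composition factor $G$ of $H$ satisfies $\diam(G)\le d(G)^\theta$, then $\diam(H)=O(N^{32+7\theta})$.
\end{prop}

\begin{cor}
\begin{enumerate}
\item For every finite vector space $V$ and every $H\le\mathrm{GL}(V)$, we have $\diam(H)\le|V|^{O(1)}$.
\item If $H\le\mathrm{S}_N$ is transitive and its alternating composition factors have degree at most $k$, then $\diam(H)\le N^{O_k(1)}$.
\item If $\diam(\mathrm{A}_N)\le N^{O(1)}$ for all $N$, then every transitive group of degree $N$ has diameter $N^{O(1)}$.
\end{enumerate}
\end{cor}

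\begin{proof}
A composition factor $G$ of a permutation group of degree $N$ has $d(G)\le N$. Indeed, take a subgroup that maps onto $G$, and pass to successive point stabilizers until the image in $G$ becomes proper. So in (1) we have $h\le|V|^{O(1)}$ by \eqref{eq:poly}. Parts (2) and (3) follow from \eqref{eq:poly}, the second proposition and the classification of finite simple groups.
\end{proof}

Singer cycles show that (1) is optimal up to the constant in the exponent.

Finally, the spectral gap of $\Gamma(G,S)$ is at least $1/(|S|\diam(G,S)^2)$, by \cite{DSC93}. The lazy random walk is within $1/(2|G|)$ of the uniform distribution at every point after $O(\log|G|)$ times the inverse gap steps. Calling the least such number of steps the mixing time, we obtain the following.

\begin{cor}
Let $G$ be a finite simple group of Lie type of rank $n$ over $\F_q$, with a symmetric generating set $S$. Then both the inverse spectral gap and the mixing time of $\Gamma(G,S)$ are at most $|S|\,q^{O(n^{3/4}(\log2n)^{5/4})}$.
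\end{cor}

\begin{thebibliography}{HMPQ19}

\bibitem[BS92]{BS92} L. Babai and \'A. Seress, \emph{On the diameter of permutation groups}, European J. Combin. 13 (1992), 231--243.

\bibitem[BDH21]{BDH} J. Bajpai, D. Dona and H. A. Helfgott, \emph{Growth estimates and diameter bounds for untwisted classical groups}, arXiv:2110.02942.

\bibitem[BDKY15]{BDKY15} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015), 2332--2373.

\bibitem[BY17]{BY17} A. Biswas and Y. Yang, \emph{A diameter bound for finite simple groups of large rank}, J. London Math. Soc. 95 (2017), 455--474; arXiv:1511.08535.

\bibitem[BGT11]{BGT11} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011), 774--819.

\bibitem[BT16]{BT16} E. Breuillard and M. Tointon, \emph{Nilprogressions and groups with moderate growth}, Adv. Math. 289 (2016), 1008--1055.

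\bibitem[DSC93]{DSC93} P. Diaconis and L. Saloff-Coste, \emph{Comparison techniques for random walk on finite groups}, Ann. Probab. 21 (1993), 2131--2156.

\bibitem[Eb23]{Eb23} S. Eberhard, \emph{Diameter of classical groups generated by transvections}, arXiv:2308.07086.

\bibitem[EJ22]{EJ22} S. Eberhard and U. Jezernik, \emph{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. 227 (2022), 149--210.

\bibitem[EMST26]{EMST26} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, \emph{Diameter bounds for arbitrary finite groups and applications}, arXiv:2604.15303.

\bibitem[EO18]{EO18} A. Erschler and N. Ozawa, \emph{Finite-dimensional representations constructed from random walks}, Comment. Math. Helv. 93 (2018), 555--586.

\bibitem[EKL24]{EKL24} S. Evra, G. Kindler and N. Lifshitz, \emph{Polynomial Bogolyubov for special linear groups via tensor rank}, preprint, 2024.

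\bibitem[GHS22]{GHS22} M. Garonzi, Z. Halasi and G. Somlai, \emph{On the diameter of Cayley graphs of classical groups with generating sets containing a transvection}, arXiv:2203.03323.

\bibitem[Gl95]{Gl95} D. Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra 174 (1995), 229--266.

\bibitem[Ha20]{Ha20} Z. Halasi, \emph{Diameter of Cayley graphs of $SL(n,p)$ with generating sets containing a transvection}, arXiv:2002.10443.

\bibitem[HMPQ19]{HMPQ19} Z. Halasi, A. Mar\'oti, L. Pyber and Y. Qiao, \emph{An improved diameter bound for finite simple groups of Lie type}, Bull. London Math. Soc. 51 (2019), 645--657; arXiv:1812.04566.

\bibitem[H08]{H08} H. A. Helfgott, \emph{Growth and generation in $\mathrm{SL}_2(\mathbb Z/p\mathbb Z)$}, Ann. of Math. 167 (2008), 601--623.

\bibitem[HS14]{HS14} H. A. Helfgott and \'A. Seress, \emph{On the diameter of permutation groups}, Ann. of Math. 179 (2014), 611--658.

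\bibitem[KV83]{KV83} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem[LS74]{LS74} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

\bibitem[LR99]{LR99} T. Leighton and S. Rao, \emph{Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}, J. ACM 46 (1999), 787--832.

\bibitem[Li17]{Li} M. W. Liebeck, \emph{Character ratios for finite groups of Lie type, and applications}, Contemp. Math. 694, Amer. Math. Soc., 2017.

\bibitem[Oz18]{Oz18} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 549--556.

\bibitem[PS16]{PS16} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016), 95--146.

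\bibitem[ST10]{ST10} Y. Shalom and T. Tao, \emph{A finitary version of Gromov's polynomial growth theorem}, Geom. Funct. Anal. 20 (2010), 1502--1547.

\end{thebibliography}

\end{document}
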